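\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}

\title{Boundary rigidity at infinity on Cartan-Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the nonlinear problem behind tensor tomography on Cartan-Hadamard manifolds: to recover the metric from the renormalized lengths of geodesics, or from the cross ratio at infinity. For manifolds of dimension $n\geq3$ with pinched negative curvature and bounded geometry, we prove that a boundary map preserving the cross ratio is induced by an isometry as soon as it is close to being so near infinity. No rate of convergence is required, and the metrics need not be close in the interior. In particular, simply connected negatively curved asymptotically hyperbolic manifolds are determined by their renormalized boundary distance. We also prove a support theorem for tensor fields of any order.
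\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Lehtonen, Railo and Salo \cite{LRS18} showed that on a Cartan-Hadamard manifold of bounded curvature, a symmetric tensor field with sufficiently fast exponential decay and vanishing geodesic X-ray transform is a potential field. For tensors of order two, this is the linearization of the problem of finding a metric from the lengths of its geodesics. On compact manifolds with boundary the nonlinear problem is known as boundary rigidity, or travel time tomography. Here we study it on the whole Cartan-Hadamard manifold.

The lengths are now infinite and must be renormalized. In negative curvature this is done by the Gromov product of two distinct points of the ideal boundary $\partial M$,
\[
(\xi|\eta)_x=\tfrac12\lim_{z\to\xi,\ z'\to\eta}\big(d(x,z)+d(x,z')-d(z,z')\big).
\]
The \emph{cross ratio} $(\xi|\eta)_x+(\xi'|\eta')_x-(\xi|\eta')_x-(\xi'|\eta)_x$ does not depend on $x$. A homeomorphism $\partial M\to\partial M'$ that preserves it is called a \emph{M\"obius map}. The question is whether every M\"obius map is induced by an isometry \cite{Bou96,Bis15}. For universal covers of closed manifolds this contains the Burns-Katok conjecture on the marked length spectrum \cite{Ota92}. For asymptotically hyperbolic manifolds it is the boundary rigidity problem introduced by Graham, Guillarmou, Stefanov and Uhlmann \cite{GGSU19}.

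\subsection{Results}

Two basic results in higher dimensions are the following (see \cite{Bou96} and \cite{SUV21}).

\begin{theoremA}
Let $S$ be a rank one symmetric space with maximal sectional curvature $-1$, and let $N$ be a $\mathrm{CAT}(-1)$ space. Every embedding $\partial S\to\partial N$ that preserves the cross ratio is induced by an isometric embedding $S\to N$.
\end{theoremA}

\begin{theoremB}
A compact simply connected manifold of dimension $n\geq3$ with nonpositive curvature and strictly convex boundary is determined by its boundary distance function.
\end{theoremB}

Theorem A needs exact symmetry, and Theorem B covers perturbations of compact support. We will remove both restrictions within the following class.

\begin{definition}
A Cartan-Hadamard manifold is \emph{pinched} if its sectional curvatures satisfy $-K_0\leq K\leq-\kappa^2<0$ and every covariant derivative of its curvature tensor is bounded.
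\end{definition}

\begin{theorem}\label{thm1}
Let $M$ and $M'$ be pinched Cartan-Hadamard manifolds of dimension $n\geq3$. Assume that the sectional curvatures of $M$ tend to $-1$ at infinity, and that those of $M'$ have upper limit at most $-1$ at infinity. Then every M\"obius map $\partial M\to\partial M'$ is induced by an isometry.
\end{theorem}

\begin{corollary}\label{corAH}
Let $g$ and $g'$ be negatively curved asymptotically hyperbolic metrics on a simply connected manifold of dimension $n\geq3$. If they have the same renormalized boundary distance, then they are related by an isometry that induces the identity on the boundary.
\end{corollary}

Theorem \ref{thm1} will follow from a result in which the geometry at infinity is unrestricted. Given a M\"obius map, identify $\partial M$ with $\partial M'$ and put
\begin{equation}\label{defD}
D(x,y)=\sup_{\xi\neq\eta}|(\xi|\eta)'_y-(\xi|\eta)_x|,\qquad D(x)=\inf_{y\in M'}D(x,y),
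\end{equation}
where primes refer to $M'$. The quantity $D(x,y)$ is, up to a constant factor, the distance between two visual metrics studied in \cite{Bis15}. The map is induced by an isometry exactly when $D\equiv0$.

\begin{theorem}\label{thm2}
Let $M$ and $M'$ be pinched Cartan-Hadamard manifolds of dimension $n\geq3$. There is $\eps_0>0$, depending only on $n$ and the bounds in the definition, such that any M\"obius map with $D\leq\eps_0$ outside some compact set, or outside some horoball, is induced by an isometry.
\end{theorem}

The next consequence is a nonlinear counterpart of \cite[Theorem 1.1]{LRS18}, with no rate of decay.

\begin{corollary}\label{cordecay}
Let $g$ and $g'$ be pinched Cartan-Hadamard metrics on the same manifold of dimension $n\geq3$, with $|g'-g|_g\to0$ at infinity. If the boundary map of the identity is M\"obius, then it is induced by an isometry.
\end{corollary}

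One of the estimates in the proof also extends Helgason's support theorem \cite{Hel99} to variable curvature. As usual, $\sigma\nabla$ is the symmetrized covariant derivative.

\begin{theorem}\label{thm3}
Let $M$ be a pinched Cartan-Hadamard manifold of dimension $n\geq3$. Let $f$ be a $C^2$ symmetric $m$-tensor field such that $f,\nabla f,\nabla^2f$ decay faster than any exponential. If $f$ integrates to zero over all geodesics that miss a closed ball $B$, then $f=\sigma\nabla h$ in $M\setminus B$ for some symmetric $(m-1)$-tensor field $h$. (For $m=0$ this means that $f=0$ there.)
\end{theorem}

For asymptotically hyperbolic manifolds, \cite{GGSU19} proves that the renormalized distance determines the Taylor series of the metric at the boundary, and gives rigidity for analytic metrics and for one-parameter deformations. Negatively curved surfaces are treated in \cite{Lef20}, and metrics in a fixed conformal class in \cite{HM26}. The linear problem near the boundary is studied in \cite{EG21} under an evenness assumption. M\"obius rigidity for compactly supported perturbations is considered in \cite{Bis16,Bis18}. We do not settle the M\"obius rigidity problem without an assumption near infinity, and in particular we do not obtain the Burns-Katok conjecture. Our curvature hypotheses are also stronger than those of \cite{LRS18}.

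The proof has three parts. Where $D$ is small, the problem reduces to a transport equation with an almost quadratic error. Negative curvature then forces $D$ to decay faster than any exponential. Finally, convexity of horospheres shows that $e^{\tau\varphi}D$ cannot have a positive finite supremum when $\varphi$ is a Busemann function and $\tau$ is large.

Several ideas are borrowed. The use of a quadratic error with interpolation goes back to local boundary rigidity and appears in \cite{GL19}. Lemma \ref{journe} is a version of Journ\'e's lemma \cite{Jou88} that allows an error, proved by the scaling method of \cite{Sim97}. The weights on spherical harmonics in Lemma \ref{slow} are those of Paternain and Salo \cite{PS23}. The conjugated averages of the X-ray transform in Proposition \ref{fast} come from \cite{UV16,SUV18,Vas20}. That proposition is allowed to lose powers of $\tau$ and derivatives, because $D$ turns out to be $O(\tau^{-\infty})$ near the weighted supremum.

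Section \ref{sec2} gives examples and Section \ref{sec3} collects geometric facts. The linearization is carried out in Section \ref{sec4}, and the two linear estimates are proved in Section \ref{sec5}. The theorems are proved in Section \ref{sec6}.

\section{Examples}\label{sec2}

Let $\overline M$ be a compact manifold with boundary defining function $\varrho$. A metric $g$ on its interior $M$ is \emph{asymptotically hyperbolic} if $\varrho^2g$ extends to a smooth metric on $\overline M$ and $|d\varrho|_{\varrho^2g}=1$ on the boundary. Then $K\to-1$ at infinity and all derivatives of the curvature are bounded. If $M$ is simply connected and negatively curved, it is therefore pinched, and its ideal boundary is the boundary of $\overline M$. The renormalized distance of \cite{GGSU19} is
\[
d_R(\xi,\eta)=\lim_{t\to0}\big(\operatorname{length}(\gamma_{\xi\eta}\cap\{\varrho\geq t\})+2\log t\big).
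\]
Fix $o\in M$. Along a geodesic ending at $\xi$, the function $d(o,\cdot)+\log\varrho$ has a limit $c(\xi)$. The limit does not depend on the geodesic, since two such geodesics approach each other and $\log\varrho$ is Lipschitz. Thus
\begin{equation}\label{dR}
d_R(\xi,\eta)=-2(\xi|\eta)_o+c(\xi)+c(\eta),
\end{equation}
and $d_R$ determines the cross ratio.

Theorem \ref{thm1} does not require a conformal compactification. For instance, it applies to pinched warped products whose curvature tends to $-1$ arbitrarily slowly. In Theorem \ref{thm2} and Corollary \ref{cordecay}, $M$ can be the universal cover of any closed negatively curved manifold.

\section{Geometric facts}\label{sec3}

From now on $M$ and $M'$ are pinched and $n\geq3$. Unless stated otherwise, constants depend only on $n$, the bounds in the definition, and the orders of the tensors and derivatives involved. We write $A\lesssim B$ for $A\leq CB$.

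\subsection{Busemann functions}

Let $b_\xi(x)=\lim_{z\to\xi}(d(x,z)-d(o,z))$. The unit vector $-\nabla b_\xi(x)$ points towards $\xi$, and
\[
\kappa(g-db_\xi^2)\leq\nabla^2b_\xi\leq\sqrt{K_0}\,(g-db_\xi^2),\qquad 2(\xi|\eta)_x=2(\xi|\eta)_o+b_\xi(x)+b_\eta(x).
\]
If $\alpha$ is the angle at $x$ between $\xi$ and $\eta$, triangle comparison gives
\begin{equation}\label{angle}
-K_0^{-1/2}\log\sin(\alpha/2)\leq(\xi|\eta)_x\leq-\kappa^{-1}\log\sin(\alpha/2).
\end{equation}

\begin{lemma}\label{buse}
For each $k\geq1$, $\nabla^kb_\xi$ is bounded uniformly in $\xi$. Moreover, $\nabla^2b_\xi(x)$ is a uniformly continuous function of the unit vector $(x,-\nabla b_\xi(x))$.
\end{lemma}

\begin{proof}
Let $r=d(z,\cdot)$ and $V=\nabla r$. We bound $\nabla^kr$ on $\{r\geq1\}$ by induction on $k\geq3$. Differentiating $|V|^2=1$ a total of $k-1$ times and commuting derivatives expresses the components of $\nabla^kr$ having an argument $V$ by lower order terms. Differentiating $k$ times shows that
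\[
\nabla_V\nabla^kr+\sum_{i=1}^k\nabla^kr(\dots,\nabla^2r\,\cdot\,,\dots)
\]
is a polynomial in lower order derivatives of $r$ and in derivatives of the curvature. Since $\nabla^2r\geq\kappa$ on $V^\perp$, this is a damped equation for the remaining components, with bounded source and bounded data at $r=1$. The bound follows, and we let $z\to\xi$.

If $z=\gamma_{x,v}(T)$ and $\xi=\gamma_{x,v}(\infty)$, the Riccati equation gives $\nabla^2r(x)-\nabla^2b_\xi(x)=O(e^{-\kappa T})$. For fixed $T$ the first term is uniformly Lipschitz in $(x,v)$. This proves the second claim.
\end{proof}

The letter $\varphi$ will denote a function $b_\xi+\text{const}$, so that $\{\varphi\leq0\}$ is a horoball. Along a unit speed geodesic $\gamma$, the function $q=\varphi\circ\gamma$ satisfies $\ddot q\geq\kappa(1-\dot q^2)$. Hence, if $\dot q(0)\geq-s$ with $0\leq s\leq1/2$,
\begin{equation}\label{convex}
\varphi(\gamma(t))-\varphi(\gamma(0))\geq c\min(t^2,t)-Cs^2,\qquad t\geq0.
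\end{equation}

\subsection{M\"obius maps}

Fix a M\"obius map and put $\Delta(\xi,\eta)=(\xi|\eta)'_y-(\xi|\eta)_x$. Invariance of the cross ratio shows that
\begin{equation}\label{three}
H(x,y,\xi)=\Delta(\xi,\eta)+\Delta(\xi,\zeta)-\Delta(\eta,\zeta)
\end{equation}
is independent of $\eta$ and $\zeta$. It is continuous in $\xi$, and for some function $c$,
\begin{equation}\label{H}
H(x,y,\xi)+H(x,y,\eta)=2\Delta(\xi,\eta),\qquad H(x,y,\xi)=b'_\xi(y)-b_\xi(x)+c(\xi).
\end{equation}
In particular $D(x,y)=\max_\xi|H(x,y,\xi)|$. Since $\max_\xi|b_\xi(x)-b_\xi(x')|=d(x,x')$, the function $D(x,y)$ is $1$-Lipschitz in each variable, and
\begin{equation}\label{rough}
|d(x,x')-d'(y,y')|\leq D(x,y)+D(x',y').
\end{equation}
So the infimum in \eqref{defD} is attained and $D(x)$ is $1$-Lipschitz.

\begin{lemma}\label{basic}
The function $D(x)$ is bounded. If $D\equiv0$, then the M\"obius map is induced by an isometry.
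\end{lemma}

\begin{proof}
Take $\xi_1,\xi_2,\xi_3$ at mutual angles $2\pi/3$ at $x$. Let $y$ be a center of the corresponding ideal triangle in $M'$, so that $(\xi_i|\xi_j)'_y\leq C$. Then $|H(x,y,\xi_i)|\leq C$ by \eqref{three}. By \eqref{angle}, any $\xi$ has a large Gromov product with at most one $\xi_i$ at $x$, and with at most one at $y$. Using a remaining $\xi_i$ in \eqref{H} gives $|H(x,y,\xi)|\leq C$.

If $D\equiv0$, then by \eqref{rough} the minimizing point $y=F(x)$ defines a distance preserving map. Such a map between complete connected manifolds of equal dimension is an isometry. It induces the given boundary map, since $b'_\xi\circ F-b_\xi$ is constant.
\end{proof}

\begin{lemma}\label{gauge}
There are $\eps_1>0$ and a smooth map $F:\{D<\eps_1\}\to M'$, with bounded derivatives of every positive order, such that $D(x,F(x))\lesssim D(x)$.
\end{lemma}

\begin{proof}
Let $\{\chi_i\}$ be a partition of unity with bounded overlap and bounded derivatives, subordinate to unit balls centered at points $x_i$. Choose finite sets $\Xi_i\subset\partial M$ of bounded cardinality whose directions are $\beta$-dense in $S_{x_i}M$. If $\chi_i(x)\neq0$ and $D(x,y)\leq1$, then $D(x_i,y)\leq2$. For $\beta$ small, \eqref{angle} then shows that the directions of $\Xi_i$ are $\frac1{10}$-dense in $S_yM'$. Put
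\[
\mathcal E(x,y)=\sum_i\chi_i(x)\sum_{\xi\in\Xi_i}H(x,y,\xi)^2,
\]
and let $y_x$ minimize $D(x,\cdot)$. We have $\frac12\nabla_y^2H^2=db'_\xi\otimes db'_\xi+H\nabla^2b'_\xi$. Thus, if $\eps_1$ is small, $\nabla_y^2\mathcal E\geq c>0$ on a ball of fixed radius about $y_x$, while $|\nabla_y\mathcal E(x,y_x)|\lesssim D(x)$. So $\mathcal E(x,\cdot)$ has a unique critical point $F(x)$ in this ball, and $d'(F(x),y_x)\lesssim D(x)$. By \eqref{rough}, the implicit function theorem and Lemma \ref{buse}, $F$ is well defined and smooth with bounded derivatives.
\end{proof}

\subsection{The unit sphere bundle}

Let $X$ be the geodesic vector field on $SM$. Symmetric tensors are identified with polynomials in $v$, so that $Xh=\sigma\nabla h$. For a function $u$ on $SM$ we write
\[
|u|_k(x)=\max_{j\leq k}\max_{v\in S_xM}|\nabla^j_{SM}u(x,v)|,\qquad [u]_m(x)=\inf_p\max_{v\in S_xM}|u(x,v)-p(v,\dots,v)|,
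\]
where $p$ runs over the symmetric $(m-1)$-tensors at $x$, and $p=0$ if $m=0$.

Let $u=\sum u_l$ be the expansion in spherical harmonics, and write $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. The component $u_l$ corresponds to a trace-free tensor $T$, and $X_+u_l$ to the trace-free part of $\sigma\nabla T$. For $u\in C_c^\infty(SM)$, the Pestov identity in \cite[Proposition 3.4]{PSU15} and the bound $K\leq-\kappa^2$ give, in the norm of $L^2(SM)$,
\begin{equation}\label{pestov}
(2l+n-3)\|X_-u_l\|^2+\kappa^2l(l+n-2)\|u_l\|^2\leq(2l+n-1)\|X_+u_l\|^2.
\end{equation}

By \emph{interpolation} we mean the following inequality on a ball of radius $\rho\leq1$:
\[
\rho^j\sup|\nabla^jq|\lesssim(\sup|q|)^{1-j/N}\Big(\max_{i\leq N}\rho^i\sup|\nabla^iq|\Big)^{j/N}.
\]

\section{Linearization}\label{sec4}

A M\"obius map has no obvious regularity beyond H\"older continuity. We will replace $H$ by a smooth function, at the cost of an almost quadratic error.

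\begin{lemma}\label{journe}
Let $N\geq2$, and let $\mathcal F_1,\mathcal F_2$ be uniformly transverse foliations of the unit ball $B\subset\R^d$. Assume that their leaves are uniformly $C^{N+1}$ and their tangent planes are uniformly continuous. Let $|u|\leq1$ and $0<E\leq1$. Suppose that for $i=1,2$ there is a function $u^{(i)}$ with $|u-u^{(i)}|\leq E$ whose derivatives of order at most $N+1$ along the leaves of $\mathcal F_i$ are bounded by $1$. Then there is a smooth $\tilde u$ on $\frac12B$ with
\[
\|\tilde u\|_{C^N}\leq C,\qquad |u-\tilde u|\leq CE^{1-1/N}.
\]
Here $C$ depends only on $d$, $N$ and the uniform bounds for the foliations.
\end{lemma}

\begin{proof}
Multiplying by a cutoff, we may assume that $u$ is supported in $\frac34B$, and extend it by zero. Let $P_{z,\rho}$ be a best uniform approximation of $u$ on $B(z,\rho)$ by polynomials of degree at most $N$. Put $\alpha=N+\frac12$, $\rho_0=E^{1/(N+1)}$ and
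\[
\Theta=\sup_{z\in\R^d,\ \rho\geq\rho_0}\rho^{-\alpha}\sup_{B(z,\rho)}|u-P_{z,\rho}|<\infty.
\]
Comparing $P_{z,\rho}$ with $P_{z,2\rho}$ and summing over dyadic scales gives, for $\rho_0\leq\rho\leq1$ and $L\geq1$,
\begin{equation}\label{tele}
\|P_{z,\rho}\|_{C^{N+1}(B(z,1))}\lesssim1+\Theta,\qquad\sup_{B(z,L\rho)}|u-P_{z,\rho}|\lesssim\Theta(L\rho)^\alpha.
\end{equation}

We claim that $\Theta\leq C$. Otherwise there is a sequence of data with $\Theta\to\infty$. Choose $z,\rho$ that realize at least half of $\Theta$. Then $\rho\to0$. The functions
\[
q(\zeta)=\Theta^{-1}\rho^{-\alpha}(u-P_{z,\rho})(z+\rho\zeta)
\]
are $O((1+|\zeta|)^\alpha)$. On the unit ball they have distance at least $\frac12$ from the polynomials of degree at most $N$. Along a subsequence, the rescaled foliations converge to two transverse families of parallel planes.

We have $E\Theta^{-1}\rho^{-\alpha}\to0$. By \eqref{tele}, on each rescaled leaf $q$ is therefore within $o(1)$ of a function whose derivatives of order $N+1$ are $O(\rho^{1/2})$. So, on compact sets, its restriction to each leaf is within $o(1)$ of a bounded polynomial of degree at most $N$ in graph coordinates. Nearby points are joined by two short pieces of leaves. Hence the functions $q$ are equicontinuous up to $o(1)$, and a subsequence converges locally uniformly. The limit is a polynomial of degree at most $N$ on each plane of both families, and is thus a polynomial. Its growth forces its degree to be at most $N$, a contradiction.

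Now let $\tilde u$ be the convolution of $u$ with a mollifier at scale $\rho_0$ that reproduces polynomials of degree at most $N$. Then $|\nabla^j(\tilde u-P_{z,\rho_0})(z)|\lesssim\rho_0^{\alpha-j}$ for $j\leq N$. Together with \eqref{tele} and $\rho_0^\alpha\leq E^{1-1/N}$, this proves the lemma.
\end{proof}

With $F$ as in Lemma \ref{gauge}, define over $\{D<\eps_1\}$
\begin{equation}\label{defu}
u(x,v)=H(x,F(x),\xi),\qquad\xi=\gamma_{x,v}(+\infty).
\end{equation}
Then $D(x)\leq\max_v|u(x,v)|\lesssim D(x)$. For fixed $\xi$, all derivatives of $u$ in $x$ are bounded. We denote the gradient in $x$ at fixed $\xi$ by $\nabla^su$, so that $Xu=\langle v,\nabla^su\rangle$. Where $dF$ is invertible, we define a symmetric $2$-tensor $f$ by
\[
(F^*g')^{-1}=g^{-1}+2f,
\]
raising and lowering indices with $g$.

\begin{proposition}\label{lin}
For each $k\geq2$ there are $\theta,C_1>0$ with the following property. Let $\tau\geq1$, and let $w>0$ be a function on $M$ such that $\log w$ is $\tau$-Lipschitz, $w\leq(C_1\tau)^{-1/\theta}$, and $D\leq w$ on $\{\varphi>c\}$. Then over $\{\varphi>c+1/\tau\}$ the tensor $f$ is defined, and there is a smooth function $\tilde u$, odd in $v$, such that
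\begin{gather}
|\tilde u|_0\lesssim w,\qquad|\tilde u|_k+|f|_k\lesssim w^{1/2},\qquad|X\tilde u-f|_k\lesssim w^{3/2},\label{lin1}\\
D\lesssim[\tilde u]_2+w^{3/2}.\label{lin2}
\end{gather}
The implied constants do not depend on $\tau$, $w$ or $c$.
\end{proposition}

\begin{proof}
Put $\rho=w^\theta$. If $C_1$ is large and $\varphi(x)>c+1/\tau$, then the ball $B(x,10\rho(x))$ lies in $\{\varphi>c\}$ and $w$ varies on it by at most a factor $2$. Interpolation in $x$ at fixed $\xi$, with $N\geq1/\theta$, gives $|\nabla^su|\lesssim w^{1-2\theta}$. By \eqref{H},
\begin{equation}\label{dF}
dF^*\big(\nabla b'_\xi(F(x))\big)=-v+\nabla^su.
\end{equation}
As $\xi$ varies, $\nabla b'_\xi(F(x))$ covers the unit sphere. So $dF$ is within $O(w^{1-2\theta})$ of an isometry, and $|f|\lesssim w^{1-2\theta}$. Since $f$ has bounded derivatives, interpolation gives $|f|_k\lesssim w^{1/2}$.

Put $E=w^{2-4\theta}$. The right side of \eqref{dF} has length one for the metric $g^{-1}+2f$. Expanding this identity gives
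\begin{equation}\label{transport}
Xu=f(v,v)+O(E).
\end{equation}
Let $\xi,\eta$ be the endpoints of $\gamma_{x,v}$. Then $(\xi|\eta)_x=0$, and by \eqref{dF} we have $|\nabla b'_\xi+\nabla b'_\eta|\lesssim w^{1-2\theta}$ at $F(x)$. Hence \eqref{H} and \eqref{angle} yield
\begin{equation}\label{flip}
u(x,v)+u(x,-v)=2(\xi|\eta)'_{F(x)}=O(E).
\end{equation}

The graphs of $-\nabla b_\xi$ and of $\nabla b_\eta$ form two foliations of $SM$. They are uniformly transverse, because the Hessians of Busemann functions are at least $\kappa$ on horospheres. By Lemma \ref{buse} they satisfy the other assumptions of Lemma \ref{journe}. The function $u$ has bounded derivatives along the first foliation, and $-u(x,-v)$ has bounded derivatives along the second. By \eqref{flip} these functions differ by $O(E)$.

We apply Lemma \ref{journe} on balls of radius $\rho$ in $SM$, rescaled to unit size. We patch the results with a partition of unity at the slowly varying scale $\rho$, and take the odd part. Using \eqref{flip} again, we obtain a smooth odd $\tilde u$ with
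\[
|u-\tilde u|\lesssim E^{1-1/N},\qquad|\nabla^j\tilde u|\lesssim\rho^{-j}\quad(j\leq N).
\]
Thus $|\tilde u|_0\lesssim w$, and $|\tilde u|_k\lesssim\rho^{-k}w^{1-k/N}$ by interpolation.

Let $r=X\tilde u-f$. By \eqref{transport}, on an orbit segment of length $\rho$ the primitive of $r$ is $O(E^{1-1/N})$. Interpolating first along the orbit and then on the ball gives
\[
|r|_k\lesssim\rho^{-k-1}E^{(1-1/N)^2(1-k/(N-1))}.
\]
For $N$ large and $\theta$ small in terms of $k$, we obtain \eqref{lin1} and $|u-\tilde u|\lesssim w^{3/2}$.

For \eqref{lin2} we may assume that $q=[\tilde u]_2(x)\leq1$, since $D\leq w\leq1$. Choose $p\in T_xM$ with $|\tilde u(x,v)-\langle p,v\rangle|\leq q$ for all $v$. Then $|p|\lesssim w+q$. For $y=\exp_{F(x)}(dF(p))$, Taylor's formula and \eqref{dF} give
\[
H(x,y,\xi)=u(x,v)-\langle p,v\rangle+O(|p|w^{1-2\theta}+|p|^2)=O(q+w^{3/2}).\qedhere
\]
\end{proof}

\section{Estimates for the transport equation}\label{sec5}

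We prove two weighted estimates for the equation $Xu=f+r$, where $f$ is a tensor field and $r$ is an error. In the first, the weight has an arbitrary fixed slope and the constants depend on it. In the second, the slope is large and the constants grow polynomially.

\subsection{Weights with fixed slope}

We begin with a maximum principle for $X_+$.

\begin{lemma}\label{bochner}
Let $\psi\in C^\infty(M)$ be bounded, with $|\nabla\psi|\leq L$ and $\nabla^2\psi\geq-\frac14\kappa^2g$. Let $T$ be a bounded smooth trace-free symmetric $l$-tensor field, $l\geq1$, with $|X_+T|_1\leq e^{-\psi}$. Then $|T|\leq C_{l,L}e^{-\psi}$.
\end{lemma}

\begin{proof}
On the bundle of orthonormal pairs $(e_1,e_2)$ put $\zeta=e_1+ie_2$ and $G=T(\zeta,\dots,\zeta)$. As $T$ is trace-free, the maximum of $|G|$ over a fibre is comparable to $|T|$. Let $Z_1,Z_2$ be the horizontal lifts of $e_1,e_2$, and let $Z=Z_1+iZ_2$. Since $g(\zeta,\zeta)=0$, we have $ZG=(X_+T)(\zeta,\dots,\zeta)$. Hence $|ZG|+|\bar ZZG|\lesssim e^{-\psi}$.

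Assume $T\not\equiv0$. For small $\beta>0$, consider a maximum point of
\[
\log|G|+\psi-\beta\sqrt{1+d(o,\cdot)^2}.
\]
Let $\Pi$ be the span of $e_1,e_2$ at this point. Moving $e_1$ or $e_2$ towards a vector $e\perp\Pi$ shows that $T(e,\zeta,\dots,\zeta)=0$. The component of $R(e_1,e_2)\zeta$ in $\Pi\otimes\mathbb C$ is $iK(\Pi)\zeta$. Therefore
\[
[Z_1,Z_2]G=-lT(R(e_1,e_2)\zeta,\zeta,\dots,\zeta)=-ilK(\Pi)G.
\]
Since $Z_1^2+Z_2^2=\bar ZZ-i[Z_1,Z_2]$, it follows that
\[
(Z_1^2+Z_2^2)\log|G|=-lK(\Pi)+\operatorname{Re}\Big(\frac{\bar ZZG}{G}-\frac{ZG\,\bar ZG}{G^2}\Big).
\]
Put $q=(|ZG|+|\bar ZZG|)/|G|$. At the maximum $|Z\log|G||\leq C$, and so $|\bar ZG/G|\leq C+q$. The second derivative test now gives
\[
0\geq l\kappa^2-\tfrac12\kappa^2-C\beta-C(q+q^2).
\]
Thus $q\geq c>0$, which means that $|G|e^\psi\leq C$ at the maximum point. Letting $\beta\to0$ proves the claim.
\end{proof}

\begin{lemma}\label{slow}
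For each $L$ there are $k$ and $C_L$ such that the following holds. Let $\psi$ be as in Lemma \ref{bochner} and put $\mu=e^{-\psi}$. Let $U\in C^\infty(SM)$ be odd in $v$, with $|U|_k\leq1$. If $XU=f+r$, where $f$ is a symmetric $2$-tensor field and $|r|_k\leq\mu$, then $[U]_2\leq C_L\mu^{4/5}$.
\end{lemma}

\begin{proof}
Let $V\in C_c^\infty(SM)$ and $l\geq s\geq3$. Using \eqref{pestov} and $X_+V_l=(XV)_{l+1}-X_-V_{l+2}$, we get
\[
\|X_-V_l\|^2+\frac{\kappa^2l}2\|V_l\|^2\leq\Big(1+\frac1l\Big)\Big[\Big(1+\frac sl\Big)\|X_-V_{l+2}\|^2+\Big(1+\frac ls\Big)\|(XV)_{l+1}\|^2\Big].
\]
Multiply by $l^{s+2}$ and sum over $l\geq s$. Since $(1+\frac1l)(1+\frac sl)\leq(1+\frac2l)^{s+2}$, the terms with $X_-$ on the right are absorbed, and
\begin{equation}\label{carl}
\sum_{l\geq s}l^{s+3}\|V_l\|^2\leq\frac8{\kappa^2s}\sum_{l>s}l^{s+3}\|(XV)_l\|^2.
\end{equation}

Fix $x_0$ and put $\Phi=\psi-L'\sqrt{1+d(x_0,\cdot)^2}$, where $L'$ exceeds the exponential rate of volume growth. If $k\geq s+3$, a cutoff argument shows that \eqref{carl} holds for $V=e^\Phi U$, with both sides finite. For $l>s$ we have
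\[
(XV)_l=e^\Phi r_l+((X\Phi)V)_l,\qquad\|((X\Phi)V)_l\|\leq(L+L')(\|V_{l-1}\|+\|V_{l+1}\|).
\]
The ratio $(l/(l-1))^{s+3}$ is bounded independently of $s$. So we may fix $s$, depending on $L$, so large that the terms containing $X\Phi$ are absorbed. The terms containing $r$ have bounded sum, because $e^\psi|r|_k\leq1$. Consequently the $L^2$ norm of $U_{\geq s}=\sum_{l\geq s}U_l$ over $B(x_0,1)$ is $O(\mu(x_0))$.

The functions $U_{\geq s}$ and $U_l$, $l\leq s+1$, are bounded in $C^k$. By interpolation and Sobolev embedding, $|U_{\geq s}|_2\lesssim\mu^\beta$ with $\beta=1-O(1/k)$. The same bound holds for $U_s$ and $U_{s+1}$.

We now descend through the odd degrees $3\leq l<s$, using
\[
X_+U_l=r_{l+1}-X_-U_{l+2}.
\]
If $|U_{l+2}|_2\lesssim\mu^\beta$ with $0<\beta\leq1$, then $|X_+U_l|_1\lesssim\mu^\beta$. (Where $\mu\geq1$ this follows from $|U|_k\leq1$.) Lemma \ref{bochner}, applied with $\beta\psi$, gives $|U_l|_0\lesssim\mu^\beta$. Interpolation gives $|U_l|_2\lesssim\mu^{\beta(1-2/k)}$. There are fewer than $s$ steps, so for large $k$ the final exponent is at least $4/5$. As $U$ is bounded, we conclude that $|U-U_1|_0\lesssim\mu^{4/5}$.
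\end{proof}

\subsection{Weights with large slope}

The next estimate is the place where $n\geq3$ is essential.

\begin{proposition}\label{fast}
For each $m\geq0$ there are $\tau_0,C_0$ such that the following holds for $\tau\geq\tau_0$. Let $u\in C(SM)$ satisfy $Xu=f+r$, where $f$ is a $C^1$ symmetric $m$-tensor field and $r\in C^2(SM)$. If $e^{\tau\varphi}(|u|_0+|f|_1+|r|_2)$ is bounded, then
\[
\sup_Me^{\tau\varphi}[u]_m\leq\tau^{C_0}\sup_Me^{\tau\varphi}|r|_2.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: rescaling.} Put $\eps=\tau^{-1/2}$. Cover $M$ by charts $x=(y,s)\in\R^{n-1}\times\R$ of a fixed size, in which $s-\varphi$ is constant and the metric has uniformly bounded derivatives. Let $\{\chi_i\}$ be a uniform partition of unity supported well inside these charts. In each chart use the coordinates
\[
z=(Y,S)=(y/\eps,\,s/\eps^2).
\]
The transition maps change $S$ by a constant, so their derivatives are bounded uniformly in $\eps$. For a tensor field $\hat f$, let $\|\hat f\|$ be the supremum over all charts of the $C^{1/2}$ norms of its components in the coordinates $z$. The derivatives of $\chi_i$ in $z$ are $O(\eps)$.

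Let $Q(x)$ be the restriction of $\nabla^2\varphi$ to the $y$-directions. It lies in a fixed compact convex set $\mathcal Q$ of positive definite forms. In the coordinates $z$ the Christoffel symbols are $O(\eps)$, except for $\Gamma^S_{YY}=-Q(x)$. For constant $Q$ we call the translation invariant connection with $\Gamma^S_{YY}=-Q$, and all other symbols zero, the \emph{model}. Its nonvertical geodesics are the parabolas
\[
t\mapsto\big(Y+t\omega,\ S+\lambda t+\tfrac12Q(\omega,\omega)t^2\big),\qquad\omega\neq0.
\]

For $\xi\in\R^n$ put $\zeta=i\xi-dS$. In the model, define $\mathsf d_Q(\xi)$ by $\sigma\nabla(e^{\zeta\cdot z}p_0)=e^{\zeta\cdot z}\mathsf d_Q(\xi)p_0$ for constant tensors $p_0$. The differential operator $d_\tau=e^{\tau\varphi}\sigma\nabla e^{-\tau\varphi}$ on $M$ then has symbol $\mathsf d_{Q(x)}(\xi)+O(\eps)$.

\emph{Step 2: averages of the X-ray transform.} Let $\mathcal W=S^{n-2}\times(-1,1)$, and choose a sequence $\vartheta_j\in C_c^\infty(\mathcal W)$ with dense span in $C_0(\mathcal W)$. For $v=(\omega,\lambda)\in\mathcal W$, let $\gamma$ be the geodesic of $M$ with initial point $z$ and velocity $v$ in the rescaled chart. Its speed is comparable to $\eps$. Define
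\[
A_j\hat f(z)=e^{\tau\varphi(z)}\int_{\mathcal W}\vartheta_j(v)\int_\R(e^{-\tau\varphi}\hat f)(\dot\gamma(t),\dots,\dot\gamma(t))\,dt\,dv.
\]
The angle between $\gamma$ and the horosphere through $z$ is $O(\eps)$. So \eqref{convex} gives
\begin{equation}\label{gauss}
\tau\big(\varphi(\gamma(t))-\varphi(z)\big)\geq c\min(t^2,|t|/\eps)-C.
\end{equation}
In particular the integral converges, and $A_jd_\tau=0$ on fields that are bounded with their first derivatives. Using a smooth cutoff in $\eps t$, write $A_j=A_j^0+A_j^\infty$. Here $A_j^0$ involves only small $|\eps t|$, for which $\gamma$ stays in the chart.

In $A_j^\infty$ use $x'=\gamma(t)$ as the variable of integration. The derivatives of the geodesic flow grow at most exponentially, and $|d\exp^{-1}|\leq1$. By \eqref{gauss}, the kernel and its first two derivatives in $z$ are therefore bounded by $\eps^{-C}e^{(C-c\tau)d(x,x')}$. The kernel is supported where $d(x,x')\geq c$. Since volume grows at most exponentially,
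\begin{equation}\label{far}
\|A_j^\infty\hat f\|_{C^2}\lesssim\eps\|\hat f\|.
\end{equation}

For small $|\eps t|$, Taylor's formula in the original chart gives
\[
\gamma(t)-z=(t\omega+\eps t^2\Gamma_1,\ \lambda t+t^2\Gamma_2),\qquad\dot\gamma(t)=(\omega+\eps t\Gamma_3,\ \lambda+t\Gamma_4).
\]
The $\Gamma_i$ are uniformly smooth functions of $(x,\omega,\eps\lambda,\eps t)$. Moreover $\Gamma_2\geq c>0$, and $\Gamma_2=\frac12Q(x)(\omega,\omega)$ when $\eps=0$. Thus $A_j^0$ has the symbol
\[
\int_{\mathcal W}\int_\R\vartheta_j(v)\chi(\eps t)\,e^{\zeta\cdot(\gamma(t)-z)}\,\dot\gamma(t)^{\otimes m}\,dt\,dv,
\]
where $\chi$ is the cutoff. The exponential is $O(e^{-ct^2})$.

We split this integral near $t=0$. For small $|t|$, passing to polar coordinates for $\gamma(t)-z$ shows, as in \cite[Section 4]{FSU08}, that it is a classical symbol of order $-1$. For $|t|$ bounded below, the map $(t,v)\mapsto\gamma(t)-z$ is a rescaled exponential map. Its Jacobian is comparable to $|t|^{n-1}$, and all its derivatives grow at most polynomially in $t$. Integration by parts then shows that this part is a Schwartz function of $\xi$.

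Both arguments remain valid after differentiation in $x$ and $\eps$, down to $\eps=0$. Hence the symbol of $A_j^0$ is $\mathsf a_{j,Q(x)}(\xi)+O(\eps)$ in $S^{-1}_{1,0}$, and its $z$-derivatives are $O(\eps)$ in that class. Here $\mathsf a_{j,Q}$ is the symbol of $A_j$ in the model, whose principal part is
\begin{equation}\label{principal}
f_0\mapsto2\pi\int_{\mathcal W}\vartheta_j(v)\,\delta(\xi\cdot v)\,f_0(v,\dots,v)\,dv.
\end{equation}

\emph{Step 3: the model problem.} We claim that $\mathsf d_Q(\xi)$ is injective and that
\begin{equation}\label{exact}
\bigcap_j\ker\mathsf a_{j,Q}(\xi)=\operatorname{ran}\mathsf d_Q(\xi).
\end{equation}
The field $e^{\zeta\cdot z}p_0$ decays like a Gaussian along each parabola. This gives the injectivity and the inclusion $\supset$.

Conversely, let $f_0$ lie in all the kernels, and put $f=e^{\zeta\cdot z}f_0$. The integral of $f$ over the parabola with initial data $(0,v)$ vanishes for $v\in\mathcal W$. It is entire in $\lambda$, so by translation invariance $f$ integrates to zero over all parabolas. For nonvertical $v$ let $h(z,v)$ be minus the integral of $f$ over the half-parabola starting from $(z,v)$.

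The change of variables $(Y,S)\mapsto(Y,S-\frac12Q(Y,Y))$ turns parabolas into lines. In the new variables $f$ decays like a Gaussian on each affine $2$-plane $\Pi$ that does not contain the vertical direction. By solenoidal injectivity in the Euclidean plane \cite[Theorem 1.2]{LRS18}, $f|_\Pi$ is the symmetrized derivative of a decaying $(m-1)$-tensor field, and this field equals $h$ on vectors tangent to $\Pi$.

For $m=0$ this gives $f=0$. For $m\geq1$ it gives $\nabla_v^mh(z,v)(e,\dots,e)=0$ whenever the span of $v$ and $e$ does not contain the vertical direction. Since $n\geq3$, such $e$ are dense and the set of nonvertical $v$ is connected. So $h(z,\cdot)$ is a homogeneous polynomial of degree $m-1$. By translation invariance $h=e^{\zeta\cdot z}p_0$, and $f=\sigma\nabla h$. This proves \eqref{exact}.

The same statements hold for the principal symbols. That of $\mathsf d_Q$ is multiplication by $i\xi\cdot v$, which is injective. If \eqref{principal} vanishes for all $j$, then $f_0$ vanishes on the intersection of $\xi^\perp$ with the open cone over $\mathcal W$. This intersection is nonempty since $n\geq3$, so $f_0$ is divisible by $\xi\cdot v$.

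The matrices $\langle\xi\rangle^{-1}\mathsf d_Q$ and $\langle\xi\rangle\mathsf a_{j,Q}$ are continuous on the product of $\mathcal Q$ with the radial compactification of $\R^n$. Put
\[
\mathsf p=(\mathsf d^*\mathsf d)^{-1}\mathsf d^*\in S^{-1}_{1,0},\qquad\pi=\mathsf d\mathsf p.
\]
By compactness there is $J$ such that, for $\mathsf a=(\mathsf a_1,\dots,\mathsf a_J)$, the matrix $\langle\xi\rangle^2\mathsf a^*\mathsf a+\pi$ is uniformly positive definite. Since $\mathsf a\pi=0$, we have
\begin{equation}\label{homotopy}
\mathsf d\mathsf p+\mathsf b\mathsf a=I,\qquad\mathsf b=(\langle\xi\rangle^2\mathsf a^*\mathsf a+\pi)^{-1}\langle\xi\rangle^2\mathsf a^*\in S^1_{1,0}.
\end{equation}
These symbols depend smoothly on $Q$. (For $m=0$, take $\mathsf p=0$ and $\pi=0$.)

\emph{Step 4: removing a potential field.} Let $A=(A_1,\dots,A_J)$. Choose cutoffs $\tilde\chi_i$ equal to $1$ near the support of $\chi_i$. Given $\hat f$ with $\|\hat f\|<\infty$, put
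\[
\hat p=\sum_i\tilde\chi_i\Op(\mathsf p_{Q(x)})\chi_i\hat f.
\]
Recall that an operator with symbol in $S^\nu_{1,0}$ maps $C^{\alpha+\nu}$ to $C^\alpha$ when both exponents are positive and not integers. Its norm is controlled by finitely many symbol seminorms. In the composition formula every remainder contains a $z$-derivative of a symbol or cutoff, and is therefore $O(\eps)$. So \eqref{homotopy} gives
\[
\hat f-d_\tau\hat p=\sum_i\tilde\chi_i\Op(\mathsf b_{Q(x)})\chi_iA^0\hat f+\hat e,\qquad\|\hat e\|\lesssim\eps\|\hat f\|.
\]
Together with \eqref{far}, this shows that for small $\eps$
\[
\|\hat f-d_\tau\hat p\|\leq\tfrac12\|\hat f\|+C\|A\hat f\|_{C^2},
\]
where the last norm is the supremum over the rescaled charts. Since $Ad_\tau\hat p=0$, we can repeat this with $\hat f-d_\tau\hat p$ in place of $\hat f$. After finitely many steps we obtain, for any $\beta>0$, a field $\hat p$ bounded in $C^{3/2}$ with
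\begin{equation}\label{almost}
\|\hat f-d_\tau\hat p\|\leq2C\|A\hat f\|_{C^2}+\beta.
\end{equation}

\emph{Step 5: conclusion.} Let $\hat f=e^{\tau\varphi}f$ and $\Lambda=\sup e^{\tau\varphi}|r|_2$. The function $u$ tends to zero at both ends of each geodesic used in $A$. So the integral of $f$ over such a geodesic is minus that of $r$. The first two derivatives of the geodesic flow grow at most exponentially, and \eqref{gauss} gives $\|A\hat f\|_{C^2}\leq\tau^C\Lambda$.

Let $p=e^{-\tau\varphi}\hat p$. In the original norms, \eqref{almost} says that
\[
|X(u-p)|\leq\tau^C(\Lambda+\beta)e^{-\tau\varphi}.
\]
For any $(x,v)$, the function $\varphi$ is nondecreasing along at least one of the rays $\gamma_{x,\pm v}$, and $u-p$ tends to zero along that ray. Integrating over it and using \eqref{convex} gives $e^{\tau\varphi}|u-p|\lesssim\tau^C(\Lambda+\beta)$. Let $\beta\to0$.
\end{proof}

\section{Proof of the main theorems}\label{sec6}

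We first show that smallness near infinity implies decay.

\begin{lemma}\label{decay}
For each $\tau\geq1$ there are $\delta_\tau,C_\tau>0$ such that if $D\leq\delta_\tau$ on $\{\varphi>0\}$, then $D\leq C_\tau e^{-\tau\varphi}$ there.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\tau$. Let $\psi=\tau T\tanh(\varphi/T)$. For large $T$, the function $\frac54\psi$ satisfies the assumptions of Lemma \ref{bochner} with $L=2\tau$. Let $k$ be given by Lemma \ref{slow}. Suppose that $D\leq\delta$ on $\{\varphi>0\}$, and put
\[
A=\sup_{\varphi>0}e^\psi D<\infty,\qquad w=\min(\delta,Ae^{-\psi}).
\]
We may assume that $A>0$. If $\delta$ is small, Proposition \ref{lin} applies to $w$.

Let $U=\chi(\varphi)\tilde u$, where $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$. Then $|U|_k\lesssim1$ and $XU=\chi f+r$, where
\[
|r|_k\lesssim w^{3/2}+\mathbf 1_{\{2\leq\varphi\leq3\}}\lesssim(1+\delta^{1/4}A^{5/4})e^{-5\psi/4}.
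\]
Apply Lemma \ref{slow} with $\mu$ equal to the last expression. By \eqref{lin2} we get
\[
D\lesssim(1+\delta^{1/5}A)e^{-\psi}\quad\text{on }\{\varphi\geq3\}.
\]
On $\{0<\varphi\leq3\}$ we have $e^\psi D\lesssim1$. Thus $A\leq C(1+\delta^{1/5}A)$, with $C$ independent of $T$ and $\delta$. For small $\delta$ this gives $A\leq2C$. Let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\eps_0=\delta_1$. Every compact set lies in a horoball, so we may assume that $D\leq\eps_0$ on $\{\varphi>0\}$. By Lemma \ref{decay}, $D\to0$ uniformly as $\varphi\to\infty$. Applying the lemma again to $\varphi-c$ with $c$ large, and recalling that $D$ is bounded, we find that
\begin{equation}\label{super}
\sup_Me^{\tau\varphi}D<\infty\quad\text{for every }\tau\geq1.
\end{equation}
By Proposition \ref{lin}, $|f|_1$ also decays faster than any exponential as $\varphi\to\infty$. Here we use that $f$ does not depend on $w$.

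Suppose that $D\not\equiv0$. Let $\tau$ be large and put $\eps=\tau^{-1/2}$. Add a constant to $\varphi$, depending on $\tau$, so that
\begin{equation}\label{norm}
\sup_Me^{\tau\varphi}D=1.
\end{equation}
None of the constants below depend on this normalization.

We first show that $D$ is very small near the level $\varphi=0$. On $\{\varphi\geq\eps\}$ we have $D\leq e^{-\sqrt\tau}$. Since $D$ is $1$-Lipschitz, $D<\eps_1$ on $\{\varphi\geq-4\eps\}$, so the function $u$ in \eqref{defu} is defined there. Fix $\xi$ and restrict $u$ to a gradient line of $\varphi$. The result has bounded derivatives of every order and is $O(e^{-\sqrt\tau})$ for $\eps\leq\varphi\leq2\eps$. Lagrange interpolation at $N$ equally spaced points of this interval shows that it is $O(\eps^N+e^{-\sqrt\tau})$ for $-4\eps\leq\varphi\leq\eps$. Hence for any fixed $\nu$ and all large $\tau$,
\[
D\leq w:=\min(\tau^{-\nu},e^{-\tau\varphi})\quad\text{on }\{\varphi>-4\eps\}.
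\]

Choose $\nu>\max(1/\theta,2C_0+2)$, where $\theta$ comes from Proposition \ref{lin} with $k=2$, and $C_0$ from Proposition \ref{fast} with $m=2$. Proposition \ref{lin} gives $\tilde u$ over $\{\varphi>-3\eps\}$. Let $\chi$ be a function of $\varphi/\eps$ that vanishes for $\varphi\leq-2\eps$ and equals $1$ for $\varphi\geq-\eps$. Then
\[
X(\chi\tilde u)=\chi f+r,\qquad r=\chi(X\tilde u-f)+(X\chi)\tilde u.
\]
We have $e^{\tau\varphi}w^{3/2}\leq\tau^{-\nu/2}$, and $e^{\tau\varphi}\leq e^{-\sqrt\tau}$ on the support of $d\chi$. By \eqref{lin1},
\[
e^{\tau\varphi}|r|_2\lesssim\tau^{1-\nu/2}+\tau^{3/2}e^{-\sqrt\tau}.
\]
The functions $e^{\tau\varphi}|\chi\tilde u|_0$ and $e^{\tau\varphi}|\chi f|_1$ are bounded. So Proposition \ref{fast} and \eqref{lin2} yield
\[
e^{\tau\varphi}D\lesssim\tau^{C_0+1-\nu/2}\quad\text{on }\{\varphi\geq-\eps\}.
\]
On $\{\varphi\leq-\eps\}$ we have $e^{\tau\varphi}D\lesssim e^{-\sqrt\tau}$, because $D$ is bounded. For large $\tau$ these two estimates contradict \eqref{norm}. Thus $D\equiv0$, and Lemma \ref{basic} completes the proof.
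\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{corAH}]
By Theorem \ref{thm2} it is enough to show that $D\to0$ at infinity. Let $x_j\to\infty$, and choose $y_j$ with $D(x_j,y_j)=D(x_j)\leq C$. By \eqref{rough}, $y_j\to\infty$. After passing to a subsequence, $(M,x_j)$ converges smoothly to $(\mathbb H^n,x_\infty)$. Similarly, $(M',y_j)$ converges to a pointed Cartan-Hadamard manifold $N$ with $K\leq-1$.

Identify the ideal boundaries with the unit tangent spheres at the base points. The Gromov products converge locally uniformly off the diagonal. Indeed, for directions at an angle bounded below, stopping the two rays at distance $T$ changes their product by $O(e^{-cT})$. By \eqref{angle} and the bound on $D(x_j,y_j)$, the boundary maps and their inverses are uniformly H\"older. So a subsequence converges uniformly to a M\"obius map $\partial\mathbb H^n\to\partial N$.

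By Theorem A there is $y\in N$ at which all Gromov products agree with those at $x_\infty$. Choose $y_j'\in M'$ converging to $y$. Applying \eqref{three} to uniformly separated triples gives $D(x_j,y_j')\to0$. Hence $D(x_j)\to0$ along the subsequence, which proves the theorem. The corollary follows from \eqref{dR}.
\end{proof}

The same proof applies whenever every pointed limit of $M$ at infinity is a rank one symmetric space with maximal curvature $-1$.

\begin{proof}[Proof of Corollary \ref{cordecay}]
The identity is bi-Lipschitz, so it induces a boundary homeomorphism. Let $x_j\to\infty$, and take limits as above with $y_j=x_j$. Since $|g'-g|_g\to0$, a subsequence of the identity maps converges to an isometry between the two limit spaces. By the Morse lemma, the $g$-ray and the $g'$-ray from $x_j$ to a given boundary point stay a uniformly bounded distance apart. So the limiting M\"obius map is the boundary map of this isometry. As before, \eqref{three} gives $D(x_j,x_j)\to0$, and Theorem \ref{thm2} applies.
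\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $B$ have center $o$ and radius $R$. Over $M\setminus B$ define $u(x,v)$ to be $-\int_0^\infty f\,dt$ along $\gamma_{x,v}$ if $Xd(o,\cdot)\geq0$, and $\int_{-\infty}^0f\,dt$ if $Xd(o,\cdot)\leq0$. Near a vector with $Xd(o,\cdot)=0$ all geodesics miss $B$, so the two formulas agree there. On the rays used in the definition,
\[
d(o,\gamma_{x,v}(t))^2\geq d(o,x)^2+t^2.
\]
It follows that $u$ is $C^2$, that $Xu=f$, and that $|u|_2$ decays faster than any exponential.

Let $x_0\notin B$. Let $\xi$ be the endpoint of the ray from $x_0$ through $o$, and put $\varphi=b_\xi-R$. Then $B\subset\{\varphi\leq0\}$ and $t_0=\varphi(x_0)>0$. Choose a function $\chi$ of $\varphi$ that vanishes for $\varphi\leq t_0/4$ and equals $1$ for $\varphi\geq t_0/2$. Since $\varphi\leq d(o,\cdot)$, Proposition \ref{fast} applies to the equation $X(\chi u)=\chi f+(X\chi)u$. It gives
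\[
[u]_m(x_0)\leq C_{f,x_0}\,\tau^{C_0}e^{-\tau t_0/2}\quad\text{for all }\tau\geq\tau_0.
\]
Thus $[u]_m=0$ outside $B$. This means that $u$ is a symmetric $(m-1)$-tensor field $h$ there, and $f=Xu=\sigma\nabla h$.
\end{proof}

\end{document}
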